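# Exact amplitude ratios for the near-critical four-state Potts model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the correlation lengths of the four-state Potts model on $\mathbb Z^2$ at inverse temperatures $\beta_c-\varepsilon$ and $\beta_c+\varepsilon$ have a ratio tending to $\sqrt3$. This is the value predicted from the existence of a bound state of two interfaces. We also compute the singular part of the free energy in units of the correlation length, and its full finite-size scaling function on a cylinder.

No exact solution of the lattice model is known away from $\beta_c$. We identify its near-critical limit on a cylinder, solve that limit, and recover the infinite-volume masses from the finite-size corrections.

## 1. Introduction

Ornstein–Zernike theory says that off-critical correlations are carried by a single particle, whose mass is the inverse correlation length. For subcritical random-cluster models it was established in [CIV08]. D'Alimonte and Manolescu [DM25] made it uniform up to the critical point in the plane, for $1\le q<4$. Their estimates, like the scaling relations of [DM22], hold up to multiplicative constants. They do not say which other particles are present near criticality, or what their masses are.

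Physics gives exact answers. Chim and Zamolodchikov [CZ92] proposed a scattering theory for the near-critical Potts model, from which Delfino and Cardy [DC98] derived universal amplitude ratios; see also [CTV99, Sea02]. The ratio of the high- to the low-temperature correlation length should be $2$ for $q\le3$. For $q>3$ two interfaces should bind, and at $q=4$ the ratio should be $\sqrt3$. The value for $q=2$ follows from the exact solution of the Ising model. To our knowledge, the literature contains no proof of the prediction for $q=4$, nor of the existence of the bound state.

The critical model with $q=4$ is now well understood. Its height function converges to the Gaussian free field [DKLM26, ADHLM26a], its loops converge to $\mathrm{CLE}_4$ [ADHLM26b], and its exponents are known [C+26]. Starting from these results, we prove the prediction.

### 1.1. Definition of the model

Spins take values in the group $\mathbb V=(\mathbb Z/2\mathbb Z)^2$ and have weight $\exp(\beta\sum_{x\sim y}1_{\sigma_x=\sigma_y})$. The critical point is $\beta_c=\log3$. In the infinite-volume measure with monochromatic boundary conditions, define the correlation length by
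$$\xi(\beta)^{-1}=\inf_{F,G}\ \liminf_{n\to\infty}-\tfrac1n\log|\mathrm{Cov}(F,G_n)|.$$
Here $F,G$ are local functions and $G_n$ is the translate of $G$ by $(n,0)$.

Write $e^\beta-1=2e^{-t}$, so that high temperature means $t>0$ and duality is $t\mapsto-t$. Let $\phi_t$ be the associated random-cluster measure. For $t>0$, let $1/\xi_t$ be the decay rate of $\phi_t[0\leftrightarrow(n,0)]$. Then $\xi_t=\xi(\beta)$; see Lemma 5.3.

On the $L\times R$ torus, set
$$Z_t(L,R)=\sum_\omega e^{t\sum_e(1/2-\omega_e)}\,2^{|\omega|}\,4^{k(\omega)}=\mathrm{Tr}\,\mathsf T_{L}^R,$$
where $k(\omega)$ counts clusters and $\mathsf T_L=\mathsf T_{L,t}$ is the positive definite Potts transfer matrix. Finally, let
$$f(t)=\lim_{N\to\infty}N^{-2}\log Z_t(N,N),\qquad \mathsf F_t(N)=\log\|\mathsf T_{N,t}\|-Nf(t).$$
Both are even in $t$.

### 1.2. Results

**Theorem 1.1.** For the four-state Potts model on $\mathbb Z^2$,
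$$\lim_{\varepsilon\downarrow0}\frac{\xi(\beta_c-\varepsilon)}{\xi(\beta_c+\varepsilon)}=\sqrt3 .$$

The second result involves the thermodynamic Bethe ansatz equations of type $D_4$ [Zam90, KM90]. Put
$$\mathsf k_+(\theta)=\frac{6\sinh5\theta}{\pi\sinh6\theta},\qquad\mathsf k_-(\theta)=\frac{6\sinh\theta}{\pi\sinh6\theta}.$$
For $r>0$ and a twist parameter $k$, the equations are
$$\begin{aligned}\varepsilon_2+\sqrt3\,\varepsilon_1&=2\sqrt3\,r\cosh\theta+\mathsf k_+*(\mathcal L_1+\sqrt3\mathcal L_2),\\ \varepsilon_2-\sqrt3\,\varepsilon_1&=\mathsf k_-*(\mathcal L_1-\sqrt3\mathcal L_2),\end{aligned}\tag{1.1}$$
where $\mathcal L_1=\sum_{j=-1}^1\log(1+e^{2\pi ijk-\varepsilon_1})$ and $\mathcal L_2=\log(1+e^{-\varepsilon_2})$. For $k=0$ they have a unique real solution with bounded $\mathcal L_1,\mathcal L_2$ [HR20]. For this solution set
$$\mathcal C(r)=\frac r{2\pi}\int_{\mathbb R}(\mathcal L_1+\sqrt3\mathcal L_2)\cosh\theta\,d\theta.\tag{1.2}$$

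**Theorem 1.2.** As $t\downarrow0$,
$$\xi_t^2\,\big(f(t)-f(0)\big)\longrightarrow\frac1{4\sqrt3}.$$
If moreover $N/\xi_t\to r\in(0,\infty)$, then $N\mathsf F_t(N)\to\mathcal C(r)$.

**Remark 1.3.** The proof shows that, near $\beta_c$, the slowest decay in the ordered phase is attained by energy correlations. Their rate is strictly below $2/\xi_t$, the cost of two separate interfaces.

**Remark 1.4.** We treat only $q=4$, the value excluded in [DM25]. It is there that the energy can be identified with a function of the free field.

### 1.3. Overview of the proof

Section 3 shows that the near-critical model on a cylinder converges to a sine-Gordon field. Reflection positivity is used, in the manner of the Reeh–Schlieder theorem, to carry the Markov property of the free field from the plane to the cylinder. Reflection positivity is also the main tool of [ADHLM26a].

Section 4 computes the ground state energy of this field. The transfer operators come from [BLZ96, BLZ97], and the light-cone picture from [DdV87]. Physical derivations assume the location of the zeros of the eigenvalues, and a relation between these eigenvalues and the energy. We prove both.

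Section 5 follows Lüscher's principle [Lüs86] that each particle appears as an exponentially small finite-size correction. Removing the contribution of winding clusters isolates the bound state.

## 2. Background on the random-cluster model

The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, are uniform in $t\in(0,1]$ and in the mesh unless stated otherwise.

### 2.1. Standard properties

We use the FKG inequality, comparison of boundary conditions, the domain Markov property, duality and the Edwards–Sokal coupling [Gri06].

Closing a set $H$ of edges gives a smaller measure. There is an increasing coupling in which the two configurations agree off the open clusters of $H$ in the larger one. There is another in which they agree off the dual clusters of $H$ in the smaller one. We call these *exploration couplings*.

Newman's inequality [New80] gives, for functions $F,G$ of finite edge sets $I,J$,
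$$|\mathrm{Cov}(F,G)|\le4\|F\|_\infty\|G\|_\infty\sum_{e\in I,\,e'\in J}\mathrm{Cov}(\omega_e,\omega_{e'}).\tag{2.1}$$

### 2.2. Near-critical theory

At scales $O(\xi_t)$, crossing probabilities of rectangles stay away from $0$ and $1$, uniformly in boundary conditions at macroscopic distance [DST17, DM22]. We refer to this as (RSW). By monotonicity it also holds when the edge parameters vary in $[-t,t]$.

(RSW) implies polynomial decay of one-arm probabilities and exponential tails for the number of interfaces crossing an annulus. It also implies (Mix): changing boundary conditions at macroscopic distance from a region changes the law there by a bounded density. Beyond scale $\xi_t$, connections of length $n$ have probability $O(e^{-cn/\xi_t})$, also under wired boundary conditions [DM22].

Let $\Delta_t(n)$ be the difference between the wired and free probabilities that the central edge of $[-n,n]^2$ is open, and put $\Delta=\Delta_0$. By [DM22],
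$$\Delta_t(n)\asymp\Delta(n)\ \ (n\le\xi_t),\qquad t\,\xi_t^2\Delta(\xi_t)\asymp1,\qquad f''(t)\lesssim\sum_{n\le\xi_t}n\Delta(n)^2.\tag{2.2}$$
By the scale-to-scale estimates of [C+26],
$$\Delta(n')/\Delta(n)=(n/n')^{1/2+o(1)}\quad\text{as }n'/n\to\infty.\tag{2.3}$$

Integrating $f''$ gives $|\phi_t[\omega_e]-\frac12|\lesssim\Delta(\xi_t)$. By monotonicity,
$$|\phi[\omega_e]-\tfrac12|\lesssim(t\xi_t^2)^{-1}\tag{2.4}$$
whenever all parameters lie in $[-t,t]$ and $e$ is at distance $\gtrsim\xi_t$ from the boundary.

For $n\ge\xi_t$, the exploration coupling gives $\Delta_t(n)\lesssim\Delta(\xi_t)e^{-cn/\xi_t}$. The $t$-derivative of $\log Z_t-LRf(t)$ is at most $2LR\,\Delta_t(R/3)$ in absolute value when $L\ge R$. Integrate it from $t$ to $\infty$, using $\xi_{t'}\lesssim(t/t')^{1/2}\xi_t$ for $t\le t'\le1$. This yields
$$|\log Z_t(L,R)-LRf(t)|\lesssim\tfrac LR\,e^{-cR/\xi_t},\qquad|R\,\mathsf F_t(R)|\lesssim e^{-cR/\xi_t}\qquad(L\ge R\ge\xi_t).\tag{2.5}$$

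### 2.3. Loops and the free field

At $t=0$, orient the loops of $\omega$ by independent fair coins. The result $\vec\omega$ is uniform among oriented loop configurations. We write $\mathbb E$ for its expectation.

Given the oriented crossings of a lattice circuit, the two sides are independent. The same observation in symmetric domains shows that the full-plane measure is reflection positive in the horizontal, vertical and diagonal lines through vertices. We call these lines *mirrors*.

The loops are the level lines of a height function $h$, taken to be even on dual vertices. Reflections act by composition with $h$. Under free boundary conditions $h$ vanishes outside all loops. On the plane and on cylinders it is defined up to an even constant. Put $\varphi=\pi h$.

**Theorem 2.1** ([DKLM26, ADHLM26a, ADHLM26b]). In the plane, and in a disc with free boundary conditions, $\varphi$ converges to the free field whose covariance has singularity $-\log|x-y|$. In the disc the field has zero boundary values, and the oriented loops converge jointly with it to its nested $\mathrm{CLE}_4$ of level loops.

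The joint convergence is what the proof in [ADHLM26b] establishes. The limiting loops are measurable functions of the field [ASW19]. They are simple and disjoint, they avoid the boundary, and only finitely many exceed any given diameter.

We write $(\chi,\chi')_\nabla=\frac1{2\pi}\int\nabla\chi\cdot\nabla\chi'$ and ${:}\cos\varphi{:}=\lim\epsilon^{-1/2}\cos\varphi_\epsilon$, where $\varphi_\epsilon$ is the circle average. Integrals of ${:}\cos\varphi{:}$ over bounded sets have all exponential moments [JSW20].

## 3. The energy field on a cylinder

Let $t\downarrow0$ along a sequence, and rescale the lattice to a mesh $\delta\asymp1/\xi_t$. Define
$$\mathcal E(g)=t\sum_eg(e)(\tfrac12-\omega_e).$$
The measure $\phi_t$ is the critical measure tilted by $e^{\mathcal E}$.

Differentiating the Laplace transform and using (2.4) shows that $\mathcal E(g)$ has uniformly bounded exponential moments of every order. Applying this at smaller scales and using (2.3) gives
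$$\|\mathcal E(g)\|_{L^4}\lesssim\rho^{5/4}\|g\|_\infty\quad\text{if }\operatorname{diam}\operatorname{supp}g\le\rho\le1.\tag{3.1}$$

**Theorem 3.1.** There are a subsequence and $\mu_*>0$ with the following property. On every critical cylinder whose rescaled circumference converges in $(0,\infty)$, the pair $(\varphi,\mathcal E)$ converges in law to $(\varphi,2\mu_*{:}\cos\varphi{:})$, where $\varphi$ is the stationary free field on the cylinder modulo $2\pi$.

Convergence refers to joint laws of integrals against test functions. We pass to subsequences without further mention.

### 3.1. The Markov property

Let $G$ be a disc or a cylinder, and let $S\Subset G$ be a small axis-parallel square.

**Lemma 3.2.** If events depending on $\vec\omega$ near $\bar S$ have probability tending to $0$ in the plane, the same holds in $G$. This remains true if the same edges near $\bar S$ are conditioned to be closed in both.

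*Proof.* Take squares $S\Subset S'\Subset S''\Subset G$. Reveal $\omega$ in $S'$, and follow each strand leaving $S'$ until it returns or hits $\partial S''$. By (Mix), the law of these data in $G$ has bounded density with respect to that in the plane. Given the data, the law of $\vec\omega$ in $S'$ depends only on the planar pairing of the endpoints on $\partial S''$.

The limiting loops are simple and disjoint. So, for a generic size of $S''$, the endpoints are $\eta$-separated with probability tending to $1$ as $\eta\to0$. In that case every planar pairing has conditional probability at least $c(\eta)$ in the plane. Indeed, the revealed region is bounded by alternately wired and free arcs. (RSW) joins them as prescribed, by open and dual paths in disjoint tubes which meet only arcs of their own type. ∎

**Lemma 3.3.** In any subsequential limit on $G$, let $\chi\in C_c^\infty(G)$, and let $X$ be a bounded function of $\mathcal E$ on a compact set disjoint from $\operatorname{supp}\chi$. For bounded $F$,
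$$\mathbb E[X\,F(\varphi+\chi)]=\mathbb E\big[X\,F(\varphi)\,e^{(\varphi,\chi)_\nabla-(\chi,\chi)_\nabla/2}\big].\tag{3.2}$$

*Proof.* Fix $\chi\in C_c^\infty(S)$ and let $Y=e^{i(\varphi,\chi)_\nabla}-e^{-(\chi,\chi)_\nabla/2}$. The main claim is that, in $G$,
$$\mathbb E[YF]\to0\quad\text{for all uniformly bounded $F$ supported at a fixed positive distance from }S.\tag{3.3}$$

**Step 1: null observables in the plane.** Consider a family $W$ of observables, indexed by the mesh, with a fixed compact support. For a mirror $\ell$ with this support strictly on one side, put $c_W(\ell)=\mathbb E[W\,\overline{\theta_\ell W}]\ge0$, where $\theta_\ell$ is the reflection. Call $W$ *tame* if all the $c_W(\ell)$ are bounded, and *null* if they all tend to $0$.

By Cauchy–Schwarz, $c_W(\ell)\to0$ implies $\mathbb E[WW']\to0$ for every tame $W'$ beyond $\ell$. Also, $c_W$ is log-convex along parallel mirrors on a given side of the support.

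Suppose $W$ is tame and $c_W(\ell)\to0$ for one mirror. The reflection of $W$ in a distant mirror at $45^\circ$ to $\ell$ lies beyond $\ell$. So $c_W\to0$ for distant mirrors in that direction, and by log-convexity for all of them. Iterating around the eight directions shows that $W$ is null. In particular $Y$ is null, by Theorem 2.1.

An *insertion* in a rectangle $U$ is a nonnegative function $\rho$ of $\vec\omega|_U$ with the following property. Its mean over the orientations of the loops contained in $U$ is at most $w(\omega|_U)$, for some $w$ with bounded expectation.

By (Mix), products of bounded observables and insertions in separated rectangles have bounded expectation, so they are tame. Suppose such a product $W$ is null and an insertion $\rho$ is separated from it by a mirror. For a distant parallel mirror, $\rho\,\overline{\theta(W\rho)}$ is tame and lies beyond the first mirror. Hence $W\rho$ is null.

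**Step 2: conditioning on four sides.** Let $\epsilon\ll\epsilon_1$ be small. Let $C_j$ be the event that the vertices of the $j$-th side of $S$ at distance between $5\epsilon$ and $\epsilon_1$ from a corner are isolated. Let $X_j$ be the oriented crossings of that side at distance more than $\epsilon_1$ from the corners.

Both are determined in a rectangle $U_j$ of half-width $\epsilon$ around the side, which stops $4\epsilon$ short of the corners. Each $U_j$ is separated by a mirror from the others and from $\operatorname{supp}\chi$.

Let $K_j$ be the event that at most $m$ strands of $U_j$ contributing to $X_j$ reach $\partial U_j$. Let $\nu_j$ be the law of $X_j$ given $C_j$ when all strands of $U_j$ are oriented independently. Then
$$\rho_j^x=\frac{1_{C_j}1_{K_j}1_{X_j=x}}{\phi_0[C_j]\,\nu_j(x)}$$
is an insertion, with $\phi_0[w]\le2^m$ uniformly in $x$. By Step 1,
$$\sup_x\Big|\mathbb E\Big[Y\prod_j\rho_j^{x_j}\Big]\Big|\to0.$$
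Sum against $\prod_j\nu_j(x_j)$, use $\phi_0[\bigcap C_j]\ge\prod\phi_0[C_j]$, and let $m\to\infty$. We obtain $\mathbb E[Y\mid X_1,\dots,X_4]\to0$ in $L^1$, under the measure conditioned on $\bigcap C_j$.

**Step 3: closing the corners.** Isolate also the remaining vertices of $\partial S$ within $5\epsilon$ of the corners. By the exploration coupling, this changes the law of $(Y,X_1,\dots,X_4)$ by $O((\epsilon/\epsilon_1)^c)$. The new measure does not depend on $\epsilon$, so the same convergence holds for it.

The $X_j$ now separate the inside of $S$ from the outside. The conditional expectation of $Y$ is therefore the same function in $G$ as in the plane, and by Lemma 3.2 it tends to $0$ in $G$ too. Removing the conditioning changes $\mathbb E[YF]$ by $O(\epsilon_1^c)$. This proves (3.3).

In the limit, the variables $(\varphi,\chi)_\nabla$ with $\chi\in C_c^\infty(S)$ thus define a zero-boundary free field, independent of everything outside $\bar S$. By Lemma 3.2, $\varphi|_S$ is almost surely the sum of this field and the harmonic extension of the outside field. The Cameron–Martin theorem gives (3.2) for $\chi$ of small support. The general case follows by composing shifts. ∎

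### 3.2. Identification of the energy

**Lemma 3.4.** There is $\mu_*>0$ such that $\mathcal E=2\mu_*{:}\cos\varphi{:}$ in the limit on every disc $D$.

*Proof.* **Step 1: $\mathcal E$ is a function of $\varphi$.** Take disjoint balls $B(x_j,2\rho)\subset D$, $j=1,2$. Let $\mathcal E_j$ be the restriction of $\mathcal E$ to $B(x_j,\rho/4)$, and $\varphi_j$ that of $\varphi$ to $B(x_j,\rho/2)$. By (3.2), the conditional law of $(\mathcal E_1,\mathcal E_2)$ given $\varphi$ is a kernel $\mathsf K(\varphi_1,\varphi_2)$.

Fix $a_1,a_2\in\{0,1\}$. Let $\mathcal A_\epsilon$ be the event that, for both $j$:

- the annulus $B(x_j,\rho)\setminus B(x_j,\rho-\epsilon)$ contains a loop around $x_j$ whose inner height has the parity of $a_j$;
- the outermost such loop has inner height $a_j$.

This event has positive limiting probability by (RSW). In the limit it is determined by $\varphi$, so conditioning on it leaves the kernel $\mathsf K$ unchanged.

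On the lattice, the interiors of the two loops are conditionally independent, with free or wired boundary conditions. Compare each with the model on $B(x_j,\rho)$ by the exploration coupling. As $\mathrm{CLE}_4$ loops avoid the boundary, the laws on $B(x_j,\rho/2)$ differ by $o_\epsilon(1)$ in total variation.

Let $\epsilon\to0$. All the free-field laws involved are equivalent on the two small balls, so
$$\mathsf K(\varphi_1,\varphi_2)=\mathsf K_{a_1}(\varphi_1)\otimes\mathsf K_{a_2}(\varphi_2)\quad\text{a.s.},\tag{3.4}$$
where $\mathsf K_a$ is the kernel for a ball with boundary height $a$.

Split $g$ into $O(\rho^{-2})$ pieces of diameter $\rho/4$. By (3.4), only pieces within distance $O(\rho)$ are conditionally correlated. Hence (3.1) gives
$$\mathbb E\,\mathrm{Var}(\mathcal E(g)\mid\varphi)\lesssim\rho^{-2}\rho^{5/2}\to0.$$
So $\mathcal E(g)=F_g(\varphi)$, where $F_g$ depends only on the field near $\operatorname{supp}g$.

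By (3.4), $F_g$ is independent of $D$ and covariant under translations. Duality and the equality $\mathsf K_0=\mathsf K_1$ give $F_g(\varphi+\pi)=-F_g(\varphi)$. Reversing orientations gives $F_g(-\varphi)=F_g(\varphi)$.

**Step 2: the function is a cosine.** Fix $\rho$. Let $g$ be the indicator of a square of side $\epsilon\ll\rho$ centred at $x$, and let $\varphi^0$ be the zero-boundary field in $B(x,\rho)$. Put
$$m_\epsilon(a)=\mathbb E[F_g(\varphi^0+a)].$$
This function is even, $\pi$-antiperiodic and independent of $x$.

The circle average of $\varphi^0$ at radius $\epsilon$ has variance $\log(\rho/\epsilon)$. It is independent of the rest of the field in $B(x,\epsilon)$. With (3.1), this bounds the $j$-th Fourier coefficient of $m_\epsilon$ by $C\epsilon^{5/4}(\epsilon/\rho)^{j^2/2}$. Therefore
$$m_\epsilon(a)=c_\epsilon\cos a+O(\epsilon^3).$$

For smooth $\chi$, write $\varphi+\chi=\varphi^0+H$ in $B(x,\rho)$, with $H$ smooth and independent of $\varphi^0$. Replacing $H$ by $H(x)$ near the square is a shift of Dirichlet norm $O(\epsilon\|\nabla H\|_\infty)$. The Cameron–Martin theorem and (3.1) give
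$$\mathbb E[F_g(\varphi+\chi)]=\mathbb E[m_\epsilon(H(x))]+O(\epsilon^{9/4})=c_\epsilon\Big(\frac\rho{\mathrm{CR}(x)}\Big)^{1/2}\cos\chi(x)+O(\epsilon^{9/4}),$$
where $\mathrm{CR}$ is the conformal radius of $D$.

Sum over the $O(\epsilon^{-2})$ squares of a partition and let $\epsilon\to0$. For every test function $g$ we get
$$\mathbb E[F_g(\varphi+\chi)]=2\mu_*\int g\,\mathrm{CR}^{-1/2}\cos\chi,$$
with $\mu_*$ independent of $D$. The variable $2\mu_*\int g\,{:}\cos\varphi{:}$ has the same shifted expectations, and these determine an element of $L^2$.

Finally, under free boundary conditions $\frac12-\phi_0[\omega_e]\asymp\Delta(\xi_t)$ in the bulk. By (2.2), $\mu_*>0$. ∎

### 3.3. Proof of Theorem 3.1

Let $X_T$ be the difference of the averages of $\varphi$ over two unit bands, one on each side of the stretch $[0,T]$ of the cylinder. Given $\omega$, it is a sum of independent signed contributions of loops.

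A winding loop between the bands contributes $\pm\pi$. Any other contributing loop meets a band, and one of diameter $d\le1$ contributes $O(d^2)$. Hence (RSW) bounds all moments of $X_T$ uniformly in the mesh, and
$$\mathbb E[X_T^2]=2\pi^2\,\mathbb E[\#\{\text{winding clusters in }[0,T]\}]+O(1)=O(T).\tag{3.5}$$

By (3.2), a subsequential limit is, on $[-T,T]$, a zero-boundary free field plus the harmonic extension of the outside field. By stationarity and (3.5), that extension is asymptotically constant near the origin as $T\to\infty$. The zero-boundary field makes the constant uniform modulo $2\pi$. This identifies $\varphi$.

The identity of Lemma 3.4 passes from large discs to the plane by the exploration coupling. It then passes to the cylinder by Lemma 3.2. ∎

Rescale the circumference to $2\pi$. A cylinder of circumference $R$ then has coupling $\mu=\mu_*(R/2\pi)^{3/2}$. Let $e^{-TH}$ be the Markov semigroup of the free field, weighted by
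$$\exp\Big(2\mu\int_{[0,T]\times S^1}{:}\cos\varphi{:}+ik(\bar\varphi_T-\bar\varphi_0)\Big),$$
where $\bar\varphi_T$ is the mean over the circle at time $T$.

The usual hypercontractive construction [GJ87] shows that this operator is compact and entire in $(\mu,k)$. It is self-adjoint for real parameters, and positivity improving for real $\mu$ and $k=0$. The ground state $\Omega$ and its energy $E(\mu,k)$ are therefore analytic near $\mathbb R\times\{0\}$. There $\langle\Omega_0,\Omega\rangle\neq0$, where $\Omega_0$ is the free vacuum.

Let $\mathsf w_t(N)$ be the mean number of winding clusters per row, on the cylinder with $N$ sites per row.

**Corollary 3.5.** Along the subsequence, if $N\delta\to R$, then
$$N\log\frac{\|\mathsf T_{N,t}\|}{\|\mathsf T_{N,0}\|}\to-2\pi E(\mu,0),\qquad N\mathsf w_t(N)\to\frac1\pi\,\partial_k^2E(\mu,0).$$

*Proof.* By (2.4), removing the tilt on a unit band changes $\log\mathbb E[e^{\mathcal E(1_{[0,T]})}]$ by $O(1)$. By (Mix), this quantity is thus additive in $T$ up to $O(1)$, uniformly in the mesh. The limits $T\to\infty$ and $t\to0$ commute, and Theorem 3.1 gives the first claim.

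Formula (3.5) also holds under this tilt. Coupling along dual circuits near the two ends shows that the mean number of winding clusters is within $O(1)$ of its value under $\phi_t$. In the continuum, the tilted second moment of $X_T$ is $T\partial_k^2E+o(T)$. This gives the second claim. ∎

## 4. The ground state energy

Write $K_1$ for the modified Bessel function. The goal of this section is the following.

**Theorem 4.1.** There are constants $\gamma_0>0$, $c_0$ and $c_2$ such that, with $r=\gamma_0\mu^{2/3}$,
$$-2\pi E(\mu,0)=\frac{r^2}{4\sqrt3}+\mathcal C(r)-c_0\qquad(\mu>0).$$
As $r\to\infty$,
$$\mathcal C(r)=\frac r\pi\big(3K_1(r)+\sqrt3K_1(\sqrt3r)\big)+O(re^{-2r}),\qquad\partial_k^2E(\mu,0)=c_2+4rK_1(r)+O(re^{-2r}).$$

### 4.1. Transfer operators

Consider $\ell^2(k+\mathbb Z)$, with position operator $n$ and shift $\mathsf S$. Tensor it with the Fock space of oscillators $[J_j,J_l]=j\delta_{j+l,0}$. Put $L_0=n^2/4+\sum_{j>0}J_{-j}J_j$ and, for $a=\pm1$,
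$$V_a(x)=\mathsf S^ae^{ix(2an+1)/4}\exp\Big(\frac a{\sqrt2}\sum_{j>0}\frac{J_{-j}}je^{ijx}\Big)\exp\Big(-\frac a{\sqrt2}\sum_{j>0}\frac{J_j}je^{-ijx}\Big).$$
On a second copy of this space, let $\bar V_a(x)$ be the operator $V_a(-x)$.

The Hilbert space of the free field is $\{Q=0\}$, where $Q=n-\bar n$. On it,
$$H=H_0-\mu\int_0^{2\pi}\sum_aV_a(x)\bar V_a(x)\,dx,\qquad H_0=L_0+\bar L_0.$$

Let $\zeta=e^{-i\pi/4}$, and define
$$\psi_+^a=V_a\zeta^{aQ},\qquad\psi_-^a=\bar V_{-a}\zeta^{-aQ},\qquad Z=\zeta^{-n-\bar n}.$$
Normal ordering gives, for $\eta,\eta'=\pm$ and $0<x-y<2\pi$,
$$\begin{gathered}\psi_\eta^a(x)\psi_{\eta'}^b(y)=\zeta^{-2\eta'ab}\psi_{\eta'}^b(y)\psi_\eta^a(x),\qquad Z\psi_\eta^a=\zeta^{-\eta a}\psi_\eta^aZ,\\ \psi_\eta^a(x+2\pi)=\zeta^{2\eta}Z^{2a}\zeta^{-2\eta aQ}\psi_\eta^a(x),\qquad(\psi_\eta^a)^*=\zeta^\eta\psi_\eta^{-a}.\end{gathered}\tag{4.1}$$
For $k=0$, $\sum a_j=0$ and $2\pi>x_1>\dots>x_{2m}>0$, it also gives
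$$\langle\Omega_0,\psi_\eta^{a_1}(x_1)\cdots\psi_\eta^{a_{2m}}(x_{2m})\Omega_0\rangle=\prod_{j<l}|e^{ix_j}-e^{ix_l}|^{a_ja_l/2}.\tag{4.2}$$

We use two auxiliary spaces.

- On $\mathbb C^2$, let $\tau=\mathrm{diag}(1,-1)$ and $\tau_\eta^{-a}=|{-a}\rangle\langle a|$.
- On $\mathbb C^3$, let $\tau=\mathrm{diag}(2,0,-2)$ and $\tau_\eta^{-a}=2^{1/4}\big(\zeta^{\eta/2}|0\rangle\langle2a|+\zeta^{-\eta/2}|{-2a}\rangle\langle0|\big)$.

They define operators $\hat A$ and $\hat B$ on $\{Q=0\}$, respectively, by the formula
$$\mathrm{tr}\Big[Z^\tau\,\mathcal P\!\exp\int_0^{2\pi}\sum_{\eta,a}\lambda_\eta\,\tau_\eta^{-a}\psi_\eta^a(x)\,dx\Big].\tag{4.3}$$
The ordering puts larger $x$ on the left. We write $\lambda_\pm^2=su^{\pm1}$ with $s=\lambda_+\lambda_-$, and $F^\pm(u)=F(e^{\pm i\pi/4}u)$.

**Lemma 4.2.** The operators $\hat A,\hat B$ are entire in $(\lambda_+,\lambda_-,k)$. For bounded $k$ their norms are at most $\exp C(1+|\lambda_+|^{4/3}+|\lambda_-|^{4/3})$. Taking adjoints conjugates the three parameters.

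If $w=\lambda_+^2$ is large with argument $\pm3\pi/4$, and $s,k$ are bounded, then
$$\|\hat A(\lambda_+,\lambda_-,k)-\hat A(\lambda_+,0,0)\|\lesssim|w|^{-1/3}+|k|,\tag{4.4}$$
and both operators are bounded. The same holds for $\hat B$, and with $\lambda_+$ and $\lambda_-$ exchanged.

*Proof.* We use the fermionic bound for vertex operators, as in [BMT88]. The tensor product of two copies of $V_a$ is a free fermion, up to zero-mode phases. Its integral against $g$ therefore has norm $O(\|g\|_2)$.

In the second factor, take the matrix element between the vacuum and a normalised coherent state. This produces the scalar
$$(1-\rho^2)^{1/4}\big(1-\rho e^{i(x-x_0)}\big)^{-1/2}.$$
If $x_0\in I$ and $1-\rho\asymp|I|$, it has modulus $\asymp|I|^{-1/4}$ on the interval $I$. Choosing $g$ to cancel it and the phases gives $\|\int_IV_a\|\lesssim|I|^{3/4}$.

Thus (4.3) is defined by Young integration. The propagator over $I$ is analytic and of norm at most $2$ when $|I|^{3/4}\max|\lambda_\eta|$ is small. This gives the growth bound. After a gauge transformation, $k$ enters only through an extra term $ik\tau/4$ in the integrand.

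The adjoint of $\hat A$ is computed term by term from (4.1). That of $\hat B$ follows from the operator identity $\hat B=\hat A^+\hat A^--1$, proved in Section 4.2.

If $\arg w=3\pi/4$ and $\lambda_-=k=0$, the integrand is anti-Hermitian, so the propagators are unitary. Divide the circle into $J\asymp|w|^{2/3}$ intervals. By Cauchy's estimate, switching on $\lambda_-$ and $k$ changes each propagator by $O(|s/w|+|k|/J)$. Multiplying gives (4.4). The other ray follows by taking adjoints. ∎

### 4.2. Reduction to the six-vertex model

From now on $\mu=\sqrt2\,s$. Define
$$A(u)=\frac{\langle\Omega_0,\hat A\Omega\rangle}{\langle\Omega_0,\Omega\rangle},\qquad B(u)=\frac{\langle\Omega_0,\hat B\Omega\rangle}{\langle\Omega_0,\Omega\rangle}.$$

**Proposition 4.3.** We have $\hat A\Omega=A\Omega$ and $A^+A^-=1+B$.

Let $k$ be small and real, outside a countable set, and put $z=i^k$. For small $s$, let $M$ be the solution close to $z$ of
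$$A(u)=M(u)+1/M(-iu)$$
near $|u|=1$, and write $\log M=\sum_m\alpha_mu^m$. Then
$$\prod_{j=0}^3M(i^ju)=z^4,\qquad-i\pi\big(E-\tfrac{k^2}2\big)=\mathcal S:=\sum_{m>0\text{ odd}}m\,i^m\alpha_m\alpha_{-m}.\tag{4.5}$$

*Proof.* By analyticity, it suffices to work with formal series in $s$ and real $k$. The equation for $M$ is uniquely solvable because $z^8\neq1$.

**Step 1: real time.** Consider integrals of products of the $V_a$ and $\bar V_a$ against bounded kernels. Their matrix elements are controlled by Onsager's inequality [JSW20],
$$\prod_{j<l}|z_j-z_l|^{a_ja_l/2}\lesssim\prod_jd_j^{-1/4},$$
where $d_j$ is the distance from $z_j$ to its nearest neighbour. The right side is integrable even for points on a circle. These integrals therefore form a $*$-algebra, acting on the domain $\mathcal D$ that they generate from the finite-energy vectors.

This algebra contains the coefficients of $\hat A$, of $\hat B$, and of the Dyson series
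$$\mathsf W(T)=\mathcal T\!\exp\Big(i\mu\int_0^T\!\!\int_0^{2\pi}\sum_aV_a(x+y)\bar V_a(x-y)\,dx\,dy\Big).$$
Apply the Taylor coefficients of $e^{-TH}$ to a vector of $\mathcal D$. The same inequality shows that the result is analytic for $\operatorname{Re}T>0$, and stays bounded and weakly continuous up to the imaginary axis. The eigenvalue equation thus continues to
$$e^{-iTH_0}\mathsf W(T)\Omega=e^{-iTE}\Omega,$$
tested against $\mathcal D$.

Since $(L_0-\bar L_0)\Omega=0$, the operator $U=i^{-n^2}\mathsf W(\pi)$ satisfies $U\Omega=e^{-i\pi E}\Omega$.

**Step 2: finitely many points.** Fix points $0<x_1<\dots<x_N<2\pi$ with signs $\eta_j$. In any of the above expressions, replace each integral by a sum over the points of the appropriate sign, and discard terms which use a point twice.

This operation respects products. The terms which use every point are the symmetrised integrands. So an identity holds as soon as it holds for almost every finite configuration.

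Put $c=\zeta-\zeta^{-1}$. On $(\mathbb C^2)^{\otimes N}$, with spins $\sigma_j=\pm1$ and raising and lowering operators $\sigma_j^\pm$, represent
$$\sqrt s\,\psi^a_{\eta_j}(x_j)\mapsto-\eta_jc\,\epsilon_j\,\sigma_j^a\,\zeta^{-a\sum_{l<j}\eta_l\sigma_l},\qquad n\mapsto k_0+\tfrac12\sum_{\eta_j=+}\sigma_j,\qquad\bar n\mapsto k_0-\tfrac12\sum_{\eta_j=-}\sigma_j.\tag{4.6}$$
We work modulo all $\epsilon_j^2$, and put $\kappa=i^{k_0}$.

The exchange relations in (4.1) hold. Distinct ordered monomials of degree $N$ give distinct matrix units, and varying $k_0\in k+\frac12\mathbb Z$ covers all values of $n$. It is therefore enough to prove identities in this representation, on $\{\sum\sigma_j=0\}$.

**Step 3: the Yang–Baxter equation.** Let $\mathsf R(x)$ be the six-vertex matrix with weights
$$1,\qquad b(x^2)=\zeta\frac{1-x^2}{1-\zeta^2x^2},\qquad\frac{-c\,\zeta x}{1-\zeta^2x^2}.$$
It satisfies the Yang–Baxter equation and $\mathsf R(x)\mathsf R(1/x)=1$, and $\mathsf R(1)$ is the flip [KBI93]. Moreover,
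$$\mathsf R(x^\eta)=\zeta^{\eta(1-\sigma\sigma')/2}\Big(1-\eta cx\sum_a\sigma^a\sigma'^{-a}\Big)+O(x^2).\tag{4.7}$$
Define
$$\mathsf t(u)=\mathrm{tr}_0\big[\kappa^{\sigma_0}\mathsf R_{0N}(u^{1/2}\epsilon_N^{\eta_N})\cdots\mathsf R_{01}(u^{1/2}\epsilon_1^{\eta_1})\big],\qquad d=\tfrac12\sum_j\eta_j.$$
Moving the diagonal factors to the left shows that $\zeta^{-d}\mathsf t(u)$ represents $\hat A(u)$. In particular the $\hat A(u)$ commute.

The same computation puts $\hat A^+\hat A^-$ in the form (4.3) on $\mathbb C^2\otimes\mathbb C^2$, with
$$\tau_\eta^{-a}=\zeta^{\eta(a\tau_2-1/2)}\tau_1^{-a}+\zeta^{\eta/2}\tau_2^{-a}.$$
The symmetric subspace is invariant and gives $\hat B$. The quotient gives $1$. Hence $\hat A^+\hat A^-=1+\hat B$.

Now let the $+$ points move left and the $-$ points move right, at unit speed. Two kinds of moves occur.

- When a $+$ point $j$ crosses a $-$ point $l$, apply $\mathsf R_{jl}(\epsilon_j\epsilon_l)$. By (4.7), this is a diagonal factor times the image of $1+\frac sc\sum_aV_a(x_j)\bar V_a(x_l)$.
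- When the first point $j$ becomes the last, apply the diagonal factor $\kappa^{-\sigma_j}\zeta^{\eta_j\sigma_jQ}$. For the reverse move, apply its inverse.

On $\{Q=0\}$ each move intertwines the transfer matrices of the two orders, by the Yang–Baxter equation or by cyclicity of the trace. Conjugation by the diagonal factor turns (4.6) for the new order into (4.6) for the old one. In the second case it also replaces $\psi(x_j)$ by $\psi(x_j+2\pi)$, as given by (4.1).

We have $s/c=i\mu/2$, which is the coefficient in $\mathsf W$ in the variables $x\pm y$. The product of the moves up to time $T$ is therefore a diagonal factor times the image of $\mathsf W(T)$. It follows that $\hat A$ commutes with $e^{-iTH_0}\mathsf W(T)$.

Consider the first non-zero coefficient of $\hat A\Omega-A\Omega$, if there is one. It is a ground state of $H_0$ and is orthogonal to $\Omega_0$, which is impossible. So $\hat A\Omega=A\Omega$.

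At time $\pi$, each $-$ point has gone once around relative to the $+$ points. In the frame of the latter, the total diagonal factor is a constant times $i^{-n^2}$.

Put $y_j=\epsilon_j^{-2\eta_j}$. Since $\mathsf R(1)$ is the flip, $\mathsf t(y_l)$ is the product of the moves that carry the point $l$ once around. Crossings between two $-$ points cancel. Thus $U$ is represented by a constant times $\prod_{\eta_l=-}\mathsf t(y_l)$.

**Step 4: the Bethe equations.** Regard the $\epsilon_j$ as small complex numbers. For generic $\kappa$ and $\epsilon$, the matrices $\zeta^{-d}\mathsf t(u)$ are diagonalisable, with eigenvalues
$$M(u)+\frac{\rho(u)}{M(-iu)},\qquad M(u)=\zeta^{-d}\kappa\prod_{p=1}^{N/2}b(v_p/u)^{-1},\qquad\rho(u)=\zeta^{-2d}\prod_jb(u/y_j).$$
The roots satisfy
$$\prod_jb(v_p/y_j)=\kappa^2\prod_{p'\neq p}\frac{b(v_p/v_{p'})}{b(v_{p'}/v_p)},\tag{4.8}$$
with no factor zero or infinite.

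This is the algebraic Bethe ansatz [KBI93], and its completeness is not affected by $\zeta$ being a root of unity. Indeed, as $\kappa\to0$, every set of $N/2$ of the $y_j$ deforms to a solution of (4.8). The corresponding Bethe vectors are non-zero, and their limiting eigenvalues are distinct.

Take an eigenvalue close to $z+z^{-1}$. Directly, $\prod_jM(i^ju)=z^4$. This identifies $M$ as the solution close to $z$, rather than the one close to $z^{-1}$. In particular no root lies near the unit circle. Calling the roots inside it *small* and the others *large*, we have for $m>0$
$$\alpha_{-m}=\frac{1-\zeta^{2m}}m\sum_{\text{small}}v_p^m,\qquad\alpha_m=\frac{1-\zeta^{-2m}}m\sum_{\text{large}}v_p^{-m}.$$

In $\prod_{\eta_l=-}\mathsf t(y_l)$, use (4.8) to eliminate the factors $b(v_p/y_l)$ with $v_p$ small. The factors involving two small roots cancel. A small and a large root with ratio $x$ contribute
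$$\frac{b(1/x)}{b(x)}=\zeta^{-2}\,\frac{1-\zeta^2x}{1-\zeta^{-2}x}.$$
Expanding the logarithms gives
$$\prod_{\eta_l=-}\mathsf t(y_l)=\mathrm{const}\cdot\exp\Big(\mathcal S+\sum_{\eta_l=-}\sum_{m>0}\alpha_m\epsilon_l^{2m}-\sum_{\eta_j=+}\sum_{m>0}\alpha_{-m}\epsilon_j^{2m}\Big).$$
The constant lies in a finite set independent of $\epsilon$. Modulo the $\epsilon_j^2$, the last two sums vanish and $\rho=1$.

Let $\Pi$ be the Riesz projection of $\hat A(1)$ at $z+z^{-1}$. On its range, $M$ and $\mathcal S$ are formal series in the commuting coefficients of $\hat A$. Step 2 transfers the two identities just obtained. The first gives the first half of (4.5).

The second says that, to any prescribed order, $\langle\Omega_0,P(Ue^{-\mathcal S})\Pi\,\cdot\,\rangle$ vanishes for some polynomial $P$ with constant coefficients and simple roots. Apply this to $\Omega$. It shows that $e^{-i\pi E-\mathcal S}$ does not depend on $s$, which is the second half of (4.5). ∎

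As a check, (4.5) gives $E(\mu,0)=-4\pi^4\mu^2/\Gamma(3/4)^4+O(\mu^4)$, which agrees with second-order perturbation theory.

**Corollary 4.4.** Put $Y=B^+B^--1$. Then
$$Y^+Y^-=\prod_{j=-1}^1(1+e^{2\pi ijk}B).\tag{4.9}$$
The meromorphic function
$$\Xi=\frac{s\partial_sB^-\cdot u\partial_uB^+-u\partial_uB^-\cdot s\partial_sB^+}{Y}$$
is invariant under $u\mapsto iu$. For small $s$ and $k$, its mean over the unit circle is $-4\pi i\,s\partial_sE$.

*Proof.* Let $M_j=M(i^ju)$ and $p_j=1/(M_{j-1}M_j)$. By (4.5), $p_0p_2=p_1p_3=\nu:=z^{-4}$. With $v=(1+p_0)/p_1$, substitution gives
$$B^+=v+p_0,\qquad B^-=\frac{1+\nu v}{p_0},\qquad Y=\frac{v(1+\nu B^+)}{p_0}=v(\nu+B^-).$$
Multiply the first expression for $Y(u)$ by the second for $Y(iu)$. This gives (4.9).

The same formulas give
$$\frac{dB^-\wedge dB^+}Y=d\log p_0\wedge d\log p_1=\frac12\sum_{j=0}^3d\log M_j\wedge d\log M_{j+1}.$$
The right side is invariant under $u\mapsto iu$. On the pair $(s\partial_s,u\partial_u)$, its constant Laurent coefficient is $4s\partial_s\mathcal S$. Analytic continuation removes the restrictions on $k$. ∎

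### 4.3. The massless eigenvalues

Let $\Sigma=\{|\arg u|\le\pi/4\}$. With $u=e^{3\theta/2}$ it becomes the strip $|\operatorname{Im}\theta|\le\pi/6$.

All our functions have order at most $2/3$ at $0$ and $\infty$. So the Phragmén–Lindelöf principle (PL) applies to them on $\Sigma$. By the minimum modulus theorem, it also applies to their reciprocals when they have no zeros there.

We will use the following inversion twice. Suppose that $|B|$ and $|Y|$ exceed a constant larger than $1$ on the strip, and that $\varepsilon_1=\log B$ and $\varepsilon_2=\log Y$ are $O(e^{|\theta|})$. By (4.9) and the definition of $Y$, the functions $g_\pm=\varepsilon_2\pm\sqrt3\varepsilon_1$ satisfy
$$g_\pm^++g_\pm^-\mp\sqrt3\,g_\pm=\mathcal L_1\pm\sqrt3\mathcal L_2.$$
The Fourier transform of $\mathsf k_\pm$ at $p$ is $(2\cosh(\pi p/6)\mp\sqrt3)^{-1}$. So $g_\pm-\mathsf k_\pm*(\mathcal L_1\pm\sqrt3\mathcal L_2)$ solves the homogeneous equation, and extends to an entire $2\pi i$-periodic function. Its growth forces
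$$g_+=c'e^\theta+c''e^{-\theta}+\mathsf k_+*(\mathcal L_1+\sqrt3\mathcal L_2),\qquad g_-=\mathsf k_-*(\mathcal L_1-\sqrt3\mathcal L_2).\tag{4.10}$$

Let $A_0(w),B_0(w),Y_0(w)$ be the eigenvalues at $\lambda_+^2=w$ and $\lambda_-=k=0$. By (4.2), $A_0$ and $B_0$ have positive Taylor coefficients. Exchanging $\lambda_+$ and $\lambda_-$ gives the same functions.

**Lemma 4.5.** On $\Sigma$ we have $|B_0|\ge3$ and $|Y_0|\ge8$. There is $\gamma>0$ such that, as $w\to\infty$ with $|\arg w|\le7\pi/8$,
$$\log B_0=\gamma w^{2/3}+o(1),\qquad\log A_0=\gamma w^{2/3}/\sqrt3+o(1).$$
In the remaining sector $B_0\to0$.

*Proof.* Summing (4.2) over all neutral sign sequences gives $2^m$ times its value for the alternating sequence. To see this, map the circle to a line and clear denominators. The claim is then the Laplace expansion of the determinant with rows $(x_j^p)_j$ and $((-1)^jx_j^p)_j$, $0\le p<m$.

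Hence $A_0/2$ is the partition function of the two-component Coulomb gas on the circle. The Jack polynomial formula of [FLS95] for this gas states that $A_0(w)=2F_0(2\pi^2w)$, where
$$F_a(x)=\sum_{m\ge0}x^m\sum_{0\le l_1\le\dots\le l_m}\ \prod_{j=1}^m\mathsf c\Big(a+l_j+\frac{j-1}4\Big),\qquad\mathsf c(a)=\Big(\frac{\Gamma(a+1/4)}{\Gamma(1/4)\Gamma(a+1)}\Big)^2.$$
Separating the terms with $l_1=0$ gives
$$F_a=F_{a+1}+x\,\mathsf c(a)F_{a+1/4}.$$

Let $\arg x=\alpha\in[0,\pi/4)$, and truncate $\mathsf c$ so that $F_a=1$ for large $a$. We show by downward induction that $F_a\neq0$ and
$$\arg F_{a+1}\le\arg F_a\le\arg F_{a+1/4}+\alpha.$$
These inequalities for larger indices put the angle between the two summands in $[0,4\alpha]\subset[0,\pi)$. So the sum is non-zero, and its argument lies between theirs.

By Hurwitz's theorem, $A_0$ has no zeros inside $\Sigma$. On the boundary rays, $|A_0^\pm|^2=1+B_0\ge4$. Hence $|A_0|\ge2$ on $\Sigma$.

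By (4.9), $Y_0/A_0^3$ has modulus $1$ on $\partial\Sigma$, so at most $1$ on $\Sigma$. Write $A_0=2(1+g_1w+g_2w^2+\cdots)$. The $w^2$ coefficient of $B_0$ is $4g_1^2$, since $B_0=A_0^+A_0^--1$. By (4.3) and the summation identity above, it is also $2(4g_2+2g_2)$.

So $g_1^2=3g_2$, which says that $Y_0/A_0^3=1+O(w^3)$. Hopf's lemma in the variable $w^2$ gives $Y_0=A_0^3$. Then $B_0^+B_0^-=1+Y_0$ shows that $B_0$ has no zeros for $|\arg w|\le\pi/2$, and that $|B_0|\ge3$ on $\Sigma$. In turn $A_0$ has no zeros for $|\arg w|\le\pi/2$.

The Borel–Carathéodory inequality now gives the growth needed for (4.10). There $c''=0$ because $A_0$ is bounded near $0$, and $c'>0$ because $A_0$ is unbounded on the positive axis. This proves the asymptotics on $\Sigma$. The two product relations extend them, in steps of $\pi/4$, to $|\arg w|\le7\pi/8$. The last claim follows by (PL). ∎

### 4.4. Absence of zeros at all couplings

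**Lemma 4.6.** For $(s,k)$ in a complex neighbourhood of a compact subset of $[0,\infty)\times\{0\}$, and for large $w=su$ with $|\arg w|\le3\pi/4$,
$$|A(u)/A_0(w)-1|\lesssim|w|^{-1/3}+|k|.$$
The same holds with $w=s/u$.

*Proof.* The vector $\Omega_0$ is an eigenvector of the adjoints of the massless operators. So (4.4) bounds $A-A_0$ and $B-B_0$ on the rays $\arg w=\pm3\pi/4$. As $|A_0|\to1$ there, the claim holds on these rays. Their opening is critical for order $2/3$, so we must show that $A/A_0$ has minimal type.

By (PL) in the complementary sector and Lemma 4.5, $|B|\le\frac12$ for large $w$ with $|\arg(-w)|\le\pi/8$. Since $A^+A^-=1+B$, the function $A$ has no large zeros within an angle $\pi/8$ of the two rays.

By the Borel–Carathéodory inequality, $w^{-2/3}\log(A/A_0)$ is bounded in slightly smaller sectors. It tends to $0$ on their central rays, and hence throughout by Vitali's theorem.

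Thus $A/A_0$ has minimal type on the rays $\arg w=\pm2\pi/3$. By (PL) it has minimal type on the whole sector $|\arg w|\le3\pi/4$. The critical case of (PL), with a majorant $C(\operatorname{Re}w^{-1/3}+|k|)$, concludes the proof. ∎

**Lemma 4.7.** For $k=0$ and every $s>0$, we have $|B|,|Y|\ge\sqrt2$ on $\Sigma$.

*Proof.* By Lemmas 4.5 and 4.6, $|B|$ and $|Y|$ are large at both ends of $\Sigma$, locally uniformly in $s$. The set of $s$ for which $|B|,|Y|>1$ on $\Sigma$ is therefore open. It contains all small $s$, by Lemma 4.5 and continuity.

At a point of its closure, $|B|,|Y|\ge1$ on $\Sigma$. Both functions are real on the positive axis, and hence at least $1$ there. The boundary values satisfy
$$|B^\pm|^2=1+Y\ge2,\qquad|Y^\pm|^2=(1+B)^3\ge8.$$
By (PL) for the reciprocals, $|B|,|Y|\ge\sqrt2$ on $\Sigma$. So the set is also closed. ∎

### 4.5. Proof of Theorem 4.1

Let $s>0$, and let $k$ be small and complex. By Lemmas 4.5–4.7, formula (4.10) applies and gives (1.1) with $r=2\gamma s^{2/3}$. The sources $\mathcal L_j$ are $O(e^{-c\cosh\theta})$, uniformly for nearby complex parameters.

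As $\operatorname{Re}\theta\to+\infty$ we have $\mathsf k_+\sim\frac6\pi e^{-\theta}$. Hence both $\varepsilon_1$ and $\varepsilon_2/\sqrt3$ equal
$$\frac r2e^\theta+\mathsf b\,e^{-\theta}+o(e^{-\theta}),\qquad\mathsf b=\frac r2+\frac{\sqrt3}\pi\int e^\theta(\mathcal L_1+\sqrt3\mathcal L_2)\,d\theta.$$
These expansions hold in the open strip and may be differentiated in $r$ and $\theta$. Along $\operatorname{Im}\theta=-\pi/12$ they give
$$\Xi=\frac49\big(r\partial_r\varepsilon_2\,\partial_\theta\varepsilon_1^+-\partial_\theta\varepsilon_2\,r\partial_r\varepsilon_1^+\big)\longrightarrow\frac{2\sqrt3\,i}9\,r\,\partial_r(r\mathsf b).$$
The same holds at $-\infty$, with $e^{-\theta}$ in the integral.

The function $\Xi$ has no poles in $\Sigma$. By Corollary 4.4 it is a holomorphic function of $u^4\in\mathbb C^*$, of order less than $\frac12$. It is bounded on a ray, so it is constant. The constant is $-4\pi i\,s\partial_sE$ for small $s$, and hence for all $s$ by analyticity.

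It follows that
$$2\pi\,\partial_rE=-\frac{\partial_r(r\mathsf b)}{2\sqrt3}.$$
Average the formulas from the two ends and integrate. With $\mathcal C(r,k)$ given by (1.2), we obtain
$$-2\pi E=\frac{r^2}{4\sqrt3}+\mathcal C(r,k)-c_0(k),$$
as an identity of germs at $k=0$.

At $k=0$, the positivity of $\mathsf k_+\pm\mathsf k_-$ gives $\varepsilon_1\ge r\cosh\theta$ and $\varepsilon_2\ge\sqrt3r\cosh\theta$. For large $r$ and $|k|\le1$, the system (1.1) is a contraction near these two functions. Its fixed point is analytic in $k$, lies within $O(e^{-r})$ of them, and agrees with our solution for small $k$. Therefore
$$\mathcal C(r,k)=\frac r\pi\Big((1+2\cos2\pi k)K_1(r)+\sqrt3K_1(\sqrt3r)\Big)+O(re^{-2r}).$$
Cauchy's estimate allows us to differentiate twice in $k$. ∎

## 5. From cylinders to the plane

### 5.1. The free energy

Along the subsequence of Theorem 3.1, the parameter $r$ is proportional to the circumference. So there is a length $\ell=\ell_t\asymp\xi_t$ such that $r=\lim N/\ell$.

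**Lemma 5.1.** Along the subsequence, $\ell^2(f(t)-f(0))\to1/(4\sqrt3)$. If $N/\ell\to r$, then $N\mathsf F_t(N)\to\mathcal C(r)$ and
$$\lim N\big(\mathsf F_t(N)-\tfrac34\mathsf w_t(N)\big)=\frac{\sqrt3}\pi\,rK_1(\sqrt3r)+O(re^{-2r}).\tag{5.1}$$

*Proof.* Put $d_N=N\mathsf F_0(N)-c_0$ and $e_t=\ell^2(f(t)-f(0))-1/(4\sqrt3)$. Corollary 3.5 and Theorem 4.1 give
$$N\mathsf F_t(N)=\mathcal C(r)+d_N-(N/\ell)^2e_t+o(1).\tag{5.2}$$
By (2.5), the left side tends to $0$ as $r\to\infty$, and so does $\mathcal C(r)$.

Every sequence $N\to\infty$ has a subsequence which occurs in (5.2) with $r$ arbitrarily large. Comparing $N$ with $2N$ thus gives $d_{2N}=4d_N+o(1)$. Since $d_N=o(N^2)$, iteration gives $d_N\to0$. Then (5.2), with $r$ large, gives $e_t\to0$. This proves the first two claims.

Winding clusters are exponentially rare for large $r$, so $c_2=0$. Formula (5.1) now follows from Theorem 4.1, since the terms in $K_1(r)$ cancel. ∎

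### 5.2. Spectral gaps

Fix $t>0$. Let $\mathsf g(L)$ be the logarithm of the ratio of the two largest eigenvalues of $\mathsf T_L$. Let $\mathsf g^0(L)$ be the same quantity on the functions invariant under global translation of the spins by $\mathbb V$.

**Proposition 5.2.** For small $t$ in the subsequence, both gaps converge as $L\to\infty$. Their limits satisfy $\ell\,\mathsf g(\infty)\to1$ and $\ell\,\mathsf g^0(\infty)\to\sqrt3$.

*Proof.* We measure lengths in units of $\ell$, and gaps and densities in units of $1/\ell$. Let $K$ be a large constant, and take $K\log L\le R\le L/K$. Put
$$\Theta(L,R)=\mathrm{Tr}\big(\mathsf T_L/\|\mathsf T_L\|\big)^R-1,$$
and define $\Theta^0$ likewise on invariant functions.

**The first gap.** By (2.5), $\Theta(L,K\log L)\le1$. Hence
$$e^{-R\mathsf g(L)}\le\Theta(L,R)\le e^{-(R-K\log L)\mathsf g(L)}.\tag{5.3}$$
Also $\Theta(R,L)\le\Theta(R,R)^{L/R}\le e^{-cL}$. The symmetry $Z(L,R)=Z(R,L)$ then gives
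$$\log(1+\Theta(L,R))=L\,\mathsf F_t(R)+O(e^{-cL}).\tag{5.4}$$

With $a=1.9$, (5.3) and (5.4) imply
$$\mathsf g(L)\wedge a=-\tfrac1R\log\big(|\mathsf F_t(R)|+e^{-aR}\big)+O\big(\tfrac{\log L}R\big).\tag{5.5}$$
Use the same $R\approx L/K$ for all sizes in $[L,L^2]$, and sum the errors along $L,L^2,L^4,\dots$. This shows that $\mathsf g(L)\wedge a$ converges as $L\to\infty$, uniformly in $t$.

Now let $t\to0$ and then $L\to\infty$ in (5.5). By Lemma 5.1, the limit is $1$.

**The invariant gap.** Let $\mathcal O$ be the event that an open cycle of the torus winds an odd number of times in the direction of length $R$. Inserting a non-zero element of $\mathbb V$ in the trace multiplies it by $\phi_t[\mathcal O^c]$. Averaging over $\mathbb V$ gives
$$1+\Theta^0=(1+\Theta)\big(1-\tfrac34\phi_t[\mathcal O]\big).\tag{5.6}$$
In particular, by the first part, $\phi_t[\mathcal O]\lesssim\Theta\le L^Ce^{-0.95R}$.

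Outside an event of probability $O(e^{-cL})$, no cluster has extent $L/4$ in the long direction. Then $\mathcal O=\{W\ge1\}$, where $W$ counts winding clusters. Coupling with the infinite cylinder along dual circuits gives
$$\phi_t[W]=L\,\mathsf w_t(R)+O(e^{-cL}).$$
Exploring clusters one at a time leaves free boundary conditions, so $\phi_t[W\ge j]\le\phi_t[W\ge1]^j$. Combining these facts with (5.4) and (5.6),
$$\log(1+\Theta^0(L,R))=L\big(\mathsf F_t(R)-\tfrac34\mathsf w_t(R)\big)+O(L^Ce^{-aR}).$$
So (5.5) holds for $\mathsf g^0$, with $\mathsf F_t-\frac34\mathsf w_t$ in place of $\mathsf F_t$. As $\sqrt3<a$, the result follows from (5.1). ∎

We next relate the gaps to infinite-volume correlations. Here $t$ is fixed, lengths are in lattice units, and constants may depend on $t$.

**Lemma 5.3.** Put $m=1/\xi_t$. Then $\mathsf g(L)\to m$. Suppose moreover that $m'<2m$ and
$$\mathrm{Cov}_{\phi_t}(\omega_e,\omega_{e'})\le Ce^{-m'\|e-e'\|_\infty}\quad\text{for all }e,e'.$$
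Then $\liminf_L\mathsf g^0(L)\ge m'$.

*Proof.* Let $P$ be the Markov operator of the spin rows $(\sigma_j)$ of the cylinder, and put $n=\lfloor L^{1/4}\rfloor$. Given the spins of a row, $\omega$ is dominated by the wired measure. So a dual circuit occurs within distance $\log^2L$ of that row, with probability tending to $1$ uniformly in the configuration further away. By the usual ratio mixing argument, the law of $\omega$ beyond that distance has density at most $2$ with respect to the stationary law.

A slab of height $n$ is therefore crossed with probability at most $e^{-mn+o(n)}$, under any such conditioning. The exploration coupling gives $\liminf\mathsf g(L)\ge m$. The reverse inequality holds because the gap bounds the decay of the spin two-point function.

Let $\mathcal G_{j,l}$ be the event that at most one cluster of the slab between rows $j$ and $l$ crosses it. Exploring the first crossing cluster shows that, for height $n+o(n)$, it fails with probability at most $e^{-2mn+o(n)}$.

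Put $n'=n-\lfloor\log^2L\rfloor$. On invariant functions with the supremum norm, define
$$\mathsf Gg=\mathbb E[g(\sigma_0)1_{\mathcal G_{0,n'}}\mid\sigma_n],\qquad\mathsf G'g=\mathbb E[g(\sigma_0)1_{\mathcal G_{-n,0}}1_{\mathcal G_{0,n}}\mid\sigma_n].$$
Both are within $\eta=e^{-2mn+o(n)}$ of $P^n$.

Prescribing the colour of a single cluster does not change the mean of an invariant function. This has two consequences.

- $\mathsf Gg(\sigma)=\mathbb E[\rho_\sigma\,g(\sigma_0)]$, where $0\le\rho_\sigma\le2$ depends only on the edges between rows $0$ and $n'$.
- $\mathsf G'g=\mathbb E[F\mid\sigma_n]$, where $|F|\le\|g\|_\infty$ depends only on the edges between rows $-n$ and $n$.

Let $\mathsf Q$ be $P$ minus the projection onto constants. Then $\mathsf G\mathsf Q^j\mathsf G'g(\sigma)$ is the covariance of two bounded functions of slabs at distance $j$. Edge covariances on the cylinder exceed those in the plane by at most $e^{-cL}$. So (2.1) gives
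$$\|\mathsf G\mathsf Q^j\mathsf G'\|\le L^Ce^{-m'j}\qquad(j\le\sqrt L).$$
Expanding $\mathsf G$ and $\mathsf G'$ around $P^n$ yields
$$\|\mathsf Q^{j+2n}\|\le L^Ce^{-m'j}+2\eta\|\mathsf Q^{j+n}\|+\eta^2\|\mathsf Q^j\|.$$
Since $\eta e^{m'n}\to0$, induction gives $\|\mathsf Q^j\|\le2L^Ce^{-m'(j-2n)}$ for multiples $j\le\sqrt L$ of $n$. The spectral radius of $\mathsf Q$ is thus at most $e^{-m'+o(1)}$. ∎

### 5.3. Proof of Theorems 1.1 and 1.2

Proposition 5.2 and Lemma 5.3 give $\ell/\xi_t\to1$. The initial sequence was arbitrary, so Lemma 5.1 proves Theorem 1.2.

Let $\xi_t^*$ be the correlation length at the dual parameter $-t$, and put $m^0=\mathsf g^0(\infty)$. We claim that $1/\xi_t^*=m^0$ for small $t$ in the subsequence.

Let $\mathrm{rk}$ be the rank of the homology of $\omega$ on the torus. Euler's formula gives
$$Z_{-t}=4Z_t\,\phi_t[4^{-\mathrm{rk}}].$$
By (5.6), the normalised low-temperature trace is therefore $4(1+\Theta^0(L,R))+O(e^{-cL/\ell})$.

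Take $R\approx L/(2K)$, and subtract the formulas for $R$ and $2R$. If $x_j$ are the $R$-th powers of the normalised eigenvalues of $\mathsf T_{L,-t}$, we get
$$\sum_jx_j(1-x_j)\le e^{-(m^0-o(1))R}.$$
Every energy level at low temperature is thus either $o(1)$ or at least $m^0-o(1)$.

As $L\to\infty$, the cylinder measures converge to the average of the four pure phases. Each phase is reflection positive, so its spectral measures are supported in $\{0\}\cup[m^0,\infty)$. The phases are mixing, so truncation removes the atom at $0$. Hence $1/\xi_t^*\ge m^0$.

Conversely, by reflection positivity and Cauchy–Schwarz, energy covariances at $-t$ decay in the distance $\|\cdot\|_\infty$ at every rate below $1/\xi_t^*$. They are proportional to edge covariances, and these are the same at $t$ by duality. Lemma 5.3 gives
$$m^0\ge\min(1/\xi_t^*,\,2/\xi_t).$$
Since $m^0\xi_t\to\sqrt3<2$, the claim follows. We conclude that $\xi_t/\xi_t^*\to\sqrt3$.

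Finally, $\beta_c-\varepsilon$ and the dual of $\beta_c+\varepsilon$ have parameters $t,t'$ with $t'/t\to1$. With a common mesh they give the same $\mu_*$, and hence the same $\ell$. So $\xi_{t'}/\xi_t\to1$, which proves Theorem 1.1. ∎
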